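\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\Q{\mathbb Q}
\def\cC{\mathcal C}
\def\cN{\mathcal N}
\def\cH{\mathcal H}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{An Infinite Energy Cascade for a Nonlinear Klein--Gordon Equation on the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct small solutions of $u_{tt}-u_{xx}+mu+u^p=0$ on the circle whose $H^s$ norm grows like $t^{(s-1)/p}$ as $t\to\infty$, for large even $p$ and explicit rational masses $m$. The proof decouples one $\Q$-resonant class from the rest of the spectrum and shows that this class carries all the energy to infinite frequency.
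\end{abstract}

\section{Introduction}
This paper is about the transfer of energy to high frequencies, over an infinite time, in a semilinear wave equation on the circle.

\subsection{The Model}
Consider the Klein--Gordon equation for a real function $u$,
\begin{equation}\label{KG}
u_{tt}-u_{xx}+mu+u^p+g\,u^{2p-1}=0,\qquad x\in\T=\R/2\pi\Z,
\end{equation}
where $m>0$, $p$ is an even integer and $g\in\R$. The main case is $g=0$. The last term is allowed because, for $4gm>1$, the conserved energy
\[
\int_\T\Big(\frac{u_t^2+u_x^2+mu^2}{2}+\frac{u^{p+1}}{p+1}+\frac{g\,u^{2p}}{2p}\Big)dx
\]
is coercive and has a single well. Write $\cH^s=H^s(\T)\times H^{s-1}(\T)$. For every $g$, data that are small in $\cH^1$ give global solutions, which stay small in $\cH^1$ and keep their initial regularity. The energy does not control the higher norms, and this leads to the problem of unbounded orbits:
\begin{quote}
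Given $s>1$, is there a global solution in $\cH^s$, bounded in $\cH^1$, whose $\cH^s$ norm is unbounded? Can this norm grow like a power of $t$?
\end{quote}

\subsection{Existing Literature}
Bourgain raised this problem for Hamiltonian dispersive equations on compact domains \cite{B96,B00}. In \cite{B96} he proved polynomial upper bounds and obtained growth for a wave equation whose linear part is modified spectrally for the purpose. For the cubic string equation, Haraux \cite{Har} asks the related question of whether a nonzero solution can tend weakly to zero.

For Schr\"odinger equations on tori, growth by an arbitrarily large but finite factor is proved in \cite{Kuk,CKSTT,GK}. On the circle, finite growth is known for wave equations with chosen convolution potentials \cite{Giu} and for a quasilinear fractional equation \cite{MM}. Unbounded orbits have been found for nonlocal modifications of the cubic nonlinearity \cite{Hani}, on the noncompact spaces $\R\times\T^d$ \cite{HPTV}, for nonlocal integrable equations \cite{GG,GL}, and for linear equations with time-dependent potentials (see, e.g., \cite{FR}). In the opposite direction, for almost every mass, sufficiently smooth solutions of \eqref{KG} of size $\eta$ keep that size during a time $\eta^{-N}$, for any given $N$ \cite{Bam,BDGS}.

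We know of no earlier example of a small solution with an unbounded Sobolev norm for an autonomous semilinear wave or Schr\"odinger equation on a compact manifold, with the usual Laplacian and a local Hamiltonian nonlinearity.

\subsection{Main Results}

\begin{theorem}[Infinite Energy Cascade]\label{main}
For every $s>1$ there exists $p_0$ with the following property. Let $p\ge p_0$ be even, let $g\in\R$, and let
\[
m=\frac{4j^2}{(p+1)(p-3)}\qquad\text{for some integer }j\ge1.
\]
Then there is $C>0$ such that, for every sufficiently small $\eta>0$, equation \eqref{KG} has a solution $(u,u_t)\in C([0,\infty);\cH^s)$ satisfying
\[
C^{-1}\eta\,(1+\eta^{p-1}t)^{\frac{r-1}{p}}\le\|(u,u_t)(t)\|_{\cH^r}\le C\eta\,(1+\eta^{p-1}t)^{\frac{r-1}{p}}
\]
for all $t\ge0$ and $1\le r\le s$. Moreover,
\[
\|u(t)\|_{L^\infty}+\|u_t(t)\|_{H^{-1}}\le C\eta\,(1+\eta^{p-1}t)^{-1/p}.
\]
\end{theorem}

In particular, the solution has positive energy and tends weakly to zero in $\cH^1$. It is also a solution on every torus $\T^d$.

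The starting point is the spectral decoupling that Paduro and Sigalotti \cite{PS} used to control two trapped ions. A spectrum made of square roots of integers splits into $\Q$-resonant classes, and the irrational winding between the classes allows one of them to be followed on its own. Square classes are also used in \cite{Kar} to list resonances of waves. In \cite{PS} a class is isolated by choosing the duration of a control. Here there is no control, so we isolate it by averaging, with errors that are integrable up to $t=\infty$.

For our masses, the class of rational frequencies is given by a Pell equation, and its dynamics is a nearest-neighbour chain. We show that certain real solutions of the chain send all their energy to infinity, and that they do so robustly. A fixed point argument then adjusts the phases and the other classes from $t=\infty$.

Reduction to a resonant chain is the strategy of \cite{CKSTT}, and construction from infinity with a topological treatment of unstable directions is familiar from \cite{CMM}. Our study of the chain is an induction on scales, as in \cite{Tao}. It relies on bounds for logarithmic time derivatives in the spirit of \cite{BC}. No result of these papers is needed in the proof.

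\subsection{Outline of the Work}
Section~\ref{sec:dec} contains the decoupling estimates. The chain is computed in Section~\ref{sec:chain} and its cascade is stated in Section~\ref{sec:cascade}, with the proof left to the appendix. Section~\ref{sec:gal} solves a boundary value problem for the Galerkin approximations, and Section~\ref{sec:main} proves Theorem~\ref{main}.

\section{A Decoupling Technique for Decaying Waves}\label{sec:dec}

Here we show that, for a wave of amplitude $t^{-1/p}$, the rational frequencies evolve almost independently of the others.

\subsection{Preliminary Definitions}
Put $\nu=10^{-3}$ and assume $p\ge3/\nu$. Define
\[
a=p-1,\qquad \cosh\vartheta=a/2\quad(\vartheta>0),\qquad \kappa=\sinh\vartheta=\tfrac12\sqrt{a^2-4}.
\]
Thus $a$ is odd and $\sqrt m=j/\kappa$. The substitution $u(t,x)=m^{1/a}\tilde u(\sqrt m\,t,\sqrt m\,x)$ turns the mass into $1$ and $g$ into $gm$. It therefore suffices to solve \eqref{KG} with $m=1$ on the circle of length $2\pi/\kappa$, where we work from now on. The linear frequencies are
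\[
\Omega_n=\sqrt{1+\kappa^2n^2}=\tfrac12\sqrt{4+(a^2-4)n^2},\qquad n\in\Z.
\]

\begin{definition}[Rational Class]
The $\Q$-resonant class of $\Omega_0=1$ is
\[
\cC=\{n\in\Z\mid \Omega_n\in\Q\}=\{n\in\Z\mid 2\Omega_n\in\Z\}.
\]
\end{definition}

\begin{lemma}[Arithmetic of the Spectrum]\label{arith}
\leavevmode
\begin{itemize}
\item[(a)] $\cC=\{n_k\mid k\in\Z\}$, where $n_k=\kappa^{-1}\sinh k\vartheta$. The corresponding frequencies are $\omega_k=\cosh k\vartheta$.
\item[(b)] Let $n,n'\notin\cC$ with $\Omega_n,\Omega_{n'}\le\Lambda$. If $\Delta\neq0$ has the form $\pm\Omega_n$ or $\pm\Omega_n\pm\Omega_{n'}$, then $|1-e^{4\pi i\Delta}|\ge(10\Lambda)^{-3}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The sequences $n_k$ and $2\omega_k$ satisfy $z_{k+1}=az_k-z_{k-1}$ and start with integers, so $n_k\in\cC$. Conversely, let $n\in\cC$ be positive and write $\kappa n=\sinh\phi$, with $\phi\ge\vartheta$. Since $a$ is odd, $2\Omega_n\equiv n\pmod 2$. Hence
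\[
n'=\kappa^{-1}\sinh(\phi-\vartheta)=(an-2\Omega_n)/2
\]
is an integer in $[0,n)$, and $\Omega_{n'}=a\Omega_n/2-\kappa^2n$ is rational. By descent, $\phi\in\vartheta\Z$.

(b) The integers $A=4\Omega_n^2$ and $B=4\Omega_{n'}^2$ are not squares. Let $l$ be the integer nearest to $2\Delta$. For $\Delta=\pm\Omega_n$, use $|l^2-A|\ge1$. Otherwise consider the four numbers $l\pm\sqrt A\pm\sqrt B$, whose product is an integer. Squaring shows that one of them can vanish only if $l=0$ and $A=B$, which would force $\Delta=0$. Each has modulus at most $9\Lambda$, so $|l-2\Delta|\ge(9\Lambda)^{-3}$.
\end{proof}

For a complex sequence $c=(c_n)_{n\in\Z}$ set
\[
\|c\|_r^2=\sum_n\Omega_n^{2r}|c_n|^2,\qquad \|c\|_*=\sum_n|c_n|,
\]
and let $\ell^2_r$ be the space with norm $\|\cdot\|_r$. Note that $\|c\|_0\le\|c\|_*\le C\|c\|_1$. Sequences supported in $\cC$ are indexed by $k$ instead of $n_k$. Fix a complex number $\iota$ with $\iota^{a-2}=-i$, and put
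\[
U_c(t,x)=2\re\sum_n\iota\,c_n\,e^{i(\Omega_nt+\kappa nx)}.
\]
The derivative $\partial_tU_c$ is always taken with $c$ frozen. Young's inequality gives
\begin{equation}\label{tame}
\|U_{c^1}\cdots U_{c^l}\|_{H^r}\le C\sum_i\|c^i\|_r\prod_{i'\ne i}\|c^{i'}\|_*,\qquad r\ge0.
\end{equation}
For $r=0$, any single term of the sum suffices.

Every real pair can be written uniquely as $(u,u_t)=\eta\,(U_c,\partial_tU_c)$, and its $\cH^r$ norm is comparable to $\eta\|c\|_r$. Introduce the slow time
\[
\tau=\tau_0+\varepsilon t,\qquad \varepsilon=\tfrac p2\,\eta^a\le1,\qquad \beta=\beta(\tau)=\varepsilon/\tau,
\]
where $\tau_0\ge1$ will depend only on $p$. A dot denotes $d/d\tau$ and a hat denotes Fourier coefficients. The equation becomes
\begin{equation}\label{modal}
\Omega_n\dot c_n=\cN_n(t,c):=\frac{i\bar\iota}{p}\,e^{-i\Omega_nt}\big(U_c^p+g\eta^aU_c^{2p-1}\big)^{\wedge}(n).
\end{equation}
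It preserves even sequences, those with $c_{-n}=c_n$.

Let $\cN^0$ be the field $\cN$ with $g=0$. If $b$ is supported in $\cC$, then $U_b$ and $\cN^0_{n_k}(t,b)$ are $4\pi$-periodic in $t$. The \textbf{decoupled field} is
\[
F_k(b)=\frac1{4\pi}\int_0^{4\pi}\cN^0_{n_k}(t,b)\,dt.
\]
Given $T>\tau_0$, let $\Pi$ be the projection on the modes with $\Omega_n\le T/\varepsilon$.

\begin{definition}[Decaying Path]
A Lipschitz path $c:[\tau_1,\tau_2]\to\ell^2_1$, with $[\tau_1,\tau_2]\subset[\tau_0,T]$, is \textbf{$M$-decaying} if
\[
\|c\|_1\le M,\qquad \|c\|_*\le M\tau^{-1/p},\qquad \|\dot c\|_1\le M/\tau.
\]
\end{definition}

Outside the appendix, constants may depend on $p$, $g$, $s$ and $M$, but never on $\eta$, $T$ or $\tau$. Along a decaying path, $p-3$ factors measured in $\|\cdot\|_*$ contribute $O(\tau^{\nu-1})$ to \eqref{tame}. We use this repeatedly.

\subsection{Approximate Decoupling of the Rational Class}

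\begin{theorem}[Approximate Decoupling]\label{dec}
Let $c=b+w$ be an $M$-decaying path on $[\tau_1,\tau_2]$, where $b$ is supported in $\cC$ and $w$ outside $\cC$.
\begin{itemize}
\item[(a)] There is a $C^1$ path $\rho$ in $\ell^2_1$, supported in $\cC$ and even if $c$ is even, such that $\rho(\tau_2)=0$, $\|\rho\|_1\le C\tau^\nu\beta$ and
\[
(\Pi\cN)_{n_k}(t,c)=F_k(b)+\omega_k\dot\rho_k+e_k,\qquad \|e\|_0\le C\tau^{\nu-1}(\beta+\|w\|_1).
\]
\item[(b)] Suppose that $\tau_2=T$, $w(T)=0$, $\|w\|_1\le\beta^{1/10}$, and $\Omega_n\dot w_n=(\Pi\cN)_n(t,c)$ for $n\notin\cC$. If $\varepsilon$ is small enough, independently of $T$, then $\|w\|_1\le\frac12\beta^{1/10}$.
\end{itemize}
\end{theorem}

\begin{proof}
There are three steps.
\begin{description}
\item[Step 1] We prove (a). By \eqref{tame}, $\|\cN\|_1\le C\tau^{\nu-1}$. Hence both $(I-\Pi)\cN$ and $\cN-\cN^0$ are $O(\tau^{\nu-1}\beta)$ in $\ell^2_0$. Also
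\[
\|\cN^0(t,c)-\cN^0(t,b)\|_0\le C\tau^{\nu-1}\|w\|_1.
\]
It remains to define $\rho$ by $\rho(\tau_2)=0$ and
\[
\omega_k\dot\rho_k=H_k(t(\tau),\tau),\qquad H_k(t,\tau)=\cN^0_{n_k}(t,b(\tau))-F_k(b(\tau)).
\]
The function $H$ is $4\pi$-periodic in $t$ with mean zero, and
\[
\|H\|_0\le C/\tau,\qquad \|\partial_\tau H\|_0\le C\tau^{\nu-2}.
\]
A period has length $4\pi\varepsilon$ in $\tau$. Each full period contributes $O(\varepsilon^2\tau^{\nu-2})$ to the integral of $H$, and an incomplete one contributes $O(\varepsilon/\tau)$. Summation gives $\|\rho\|_1\le C\varepsilon\tau^{\nu-1}$.

\item[Step 2] We turn to (b). Let $\langle\cdot\rangle$ denote the spatial mean. Since $\Pi w=w$, equation \eqref{modal} gives
\begin{align*}
\frac{d}{d\tau}\|w\|_1^2&=-\frac1p\big\langle(U_c^p+g\eta^aU_c^{2p-1})\,\partial_tU_w\big\rangle\\
&=-\Big\langle\Big(\frac1pU_b^p+U_b^{p-1}U_w\Big)\partial_tU_w\Big\rangle+O\big(\tau^{\nu-1}(\|w\|_1^3+\beta)\big).
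\end{align*}
Work on a subinterval $[\sigma,\sigma']$ with $\sigma'\le2\sigma$, and put $\Lambda=\beta(\sigma)^{-1/8}$. Let $v$ be the part of $w$ with $\Omega_n\le\Lambda$. Then
\[
\|U_{w-v}\|_{L^2}+\|\partial_tU_{w-v}\|_{H^{-1}}\le C\Lambda^{-1}\|w\|_1,
\]
while $U_b^p$ and $U_b^{p-1}U_w$ are $O(\tau^{\nu-1})$ in $H^1$. As $\frac18+\frac1{10}=\frac9{40}<\frac3{10}$, we obtain
\begin{equation}\label{wenergy}
\frac{d}{d\tau}\|w\|_1^2=-\Big\langle\frac1pU_b^p\,\partial_tU_v+\frac12U_b^{p-1}\,\partial_t(U_v^2)\Big\rangle+O(\tau^{\nu-1}\beta^{9/40}).
\end{equation}

\item[Step 3] Expand $U_v$ in modes. The mean in \eqref{wenergy} becomes a sum of $O(\Lambda^2)$ terms $G(t,\tau)$ with
\[
G(t+4\pi,\tau)=e^{4\pi i\Delta}G(t,\tau),\qquad |G|\le C\tau^{\nu-1},\qquad |\partial_\tau G|\le C\tau^{\nu-2}.
\]
Here $\Delta=\pm\Omega_n$ or $\pm\Omega_n\pm\Omega_{n'}$, with $n,n'\notin\cC$. Each term carries the factor $i\Delta$ produced by $\partial_t$, so the terms with $\Delta=0$ vanish. For the others, shifting $\tau$ by $4\pi\varepsilon$ shows that
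\[
(1-e^{4\pi i\Delta})\int_\sigma^{\sigma'}G(t(\tau),\tau)\,d\tau=O(\varepsilon\sigma^{\nu-1}).
\]
By Lemma~\ref{arith}(b), their total integral is $O(\Lambda^5\sigma^\nu\beta)=O(\sigma^\nu\beta^{3/8})$. Thus $\|w\|_1^2$ changes by $O(\sigma^\nu\beta^{9/40})$ on $[\sigma,\sigma']$. Adding over dyadic intervals from $\tau$ to $T$ gives
\[
\|w(\tau)\|_1^2\le C\tau^\nu\beta^{9/40}\le C\varepsilon^{1/40}\beta^{1/5},
\]
which proves (b).\qedhere
\end{description}
\end{proof}

\section{Cascade for the Klein--Gordon Equation}

We now study the decoupled field and lift its cascade to the full equation.

\subsection{The Decoupled Chain}\label{sec:chain}

\begin{proposition}[Form of the Decoupled Field]
For every $k\in\Z$,
\begin{equation}\label{F}
F_k(b)=b_{k-1}^a\bar b_{k-2}+b_{k+1}^a\bar b_{k+2}-a\,\bar b_k^{\,a-1}b_{k+1}b_{k-1}.
\end{equation}
\end{proposition}

\begin{proof}
A monomial survives the averages in $x$ and $t$ exactly when it corresponds to a relation $\sum_{i=0}^p\pm(\omega_{k_i},n_{k_i})=0$. Since $\omega_k\pm\kappa n_k=e^{\pm k\vartheta}$, this means that $P(z)=\sum_i\pm z^{k_i}$ vanishes at $e^{\pm\vartheta}$. Equivalently, $P=(z-a+z^{-1})Q$ for a Laurent polynomial $Q$ with integer coefficients. As $p+1$ is odd, $P\ne0$. Writing $|\cdot|$ for the sum of the moduli of the coefficients, we have
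\[
a+2\ge|P|\ge(a-2)|Q|.
\]
Hence $|Q|=1$ and $|P|=p+1$, so that no two terms cancel. The only relations are thus those in which $a$ copies of a mode balance its two neighbours.

The corresponding coefficient of $e^{i(\omega_kt+\kappa n_kx)}$ in $U_b^p$ is
\[
p\,\iota^{a-1}\big(b_{k-1}^a\bar b_{k-2}+b_{k+1}^a\bar b_{k+2}\big)+pa\,\iota^{3-a}\,\bar b_k^{\,a-1}b_{k+1}b_{k-1}.
\]
Multiply by $i\bar\iota/p$ and use $\iota^{a-2}=-i$.
\end{proof}

The field $F$ preserves real sequences. For real $q$ and $y$, let $J(q)y$ be the part of $\im F(q+iy)$ that is linear in $y$. In the associated quadratic form the terms $y_ky_{k+1}$ cancel, leaving
\begin{equation}\label{form}
\sum_ky_k(J(q)y)_k=\sum_k\Big(a(a-1)q_k^{a-2}q_{k+1}q_{k-1}\,y_k^2-2q_k^a\,y_{k-1}y_{k+1}\Big).
\end{equation}

\subsection{Cascade in the Decoupled Chain}\label{sec:cascade}

\begin{proposition}[Robust Cascade]\label{cascade}
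For every sufficiently large odd $a$ there are constants $\tau_0\ge1$, $\delta>0$, $C_*>0$ and a real, even, finitely supported sequence $q^0$, with $\|q^0\|_1^2\ge2$, such that the following holds. Let $q\in C^1([\tau_0,T];\ell^2_1)$ be real and even, and suppose that
\[
\omega_k\dot q_k=F_k(q)+e_k,\qquad \|e\|_0\le\delta\tau^{-21/20},\qquad \|q(\tau_0)-q^0\|_1\le\delta.
\]
Then, on $[\tau_0,T]$,
\begin{equation}\label{decay}
\|q\|_1\le2,\qquad \|q\|_*\le C_*\tau^{-1/p},
\end{equation}
and for all real $y\in\ell^2_1$,
\begin{equation}\label{accretive}
\sum_ky_k(J(q)y)_k\ge-\frac\nu\tau\,\|y\|_{1/2}^2.
\end{equation}
\end{proposition}

The proof is in the appendix. Estimate \eqref{decay} expresses the cascade. Estimate \eqref{accretive} says that imaginary perturbations are almost not amplified when time runs backwards.

\subsection{Cascade in the Galerkin Approximations}\label{sec:gal}

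Proposition~\ref{cascade} controls the real part forwards in time, whereas \eqref{accretive} and Theorem~\ref{dec}(b) control the rest backwards. We therefore prescribe these parts at opposite ends of $[\tau_0,T]$. Write $c=q+iy+w$, with $q,y$ real and supported in $\cC$, and $w$ supported outside $\cC$.

\begin{proposition}[Boundary Value Problem]\label{bvp}
Let $\varepsilon$ be sufficiently small. For every $T>\tau_0$, the finite-dimensional system $\Omega_n\dot c_n=(\Pi\cN)_n(t,c)$, $c=\Pi c$, has a solution on $[\tau_0,T]$ with $q(\tau_0)=q^0$ and
\begin{gather}
\|q\|_1\le3,\qquad \|q\|_*\le(C_*+1)\tau^{-1/p},\label{qb}\\
\|y\|_1\le\beta^{1/12},\qquad \|w\|_1\le\beta^{1/10}.\label{hb}
\end{gather}
\end{proposition}

\begin{proof}
For small $\varepsilon$ we have $\Pi q^0=q^0$, and \eqref{qb}--\eqref{hb} imply $\|c\|_1\le5$ and $\|c\|_*\le(C_*+2)\tau^{-1/p}$. They therefore imply $\|\cN(t,c)\|_0\le M_0/\tau$ for a constant $M_0$. Put $M=\max\{5,C_*+2,2M_0\}$.

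Let $\mathcal K$ be the set of even Lipschitz paths $h=iy+w$ on $[\tau_0,T]$ that satisfy $\Pi h=h$, \eqref{hb} and $\|\dot h\|_1\le M_0/\tau$. This set is convex and compact for uniform convergence. We construct a map from $\mathcal K$ to itself.

\begin{description}
\item[Step 1] Given $h\in\mathcal K$, solve forwards
\[
\omega_k\dot q_k=\re(\Pi\cN)_{n_k}(t,q+h),\qquad q(\tau_0)=q^0.
\]
Let $[\tau_0,\tau_2]$ be the largest interval on which \eqref{qb} holds. There $q+h$ is $M$-decaying. Take $\rho$ from Theorem~\ref{dec}(a) and set $\tilde q=q-\re\rho$.

By \eqref{F}, the first two derivatives of $F$ on $\ell^2_0$ are $O(\tau^{\nu-1})$ at sequences of $\|\cdot\|_*$-norm $O(\tau^{-1/p})$. Hence
\[
\omega_k\dot{\tilde q}_k=F_k(\tilde q)+e_k,\qquad \|e\|_0\le C\tau^{\nu-1}\beta^{1/12},\qquad \|\tilde q(\tau_0)-q^0\|_1\le C\varepsilon.
\]
Since $\frac1{12}-\nu>\frac1{20}$, Proposition~\ref{cascade} applies to $\tilde q$ when $\varepsilon$ is small. Together with the bound on $\rho$, it makes \eqref{qb} strict. Thus $\tau_2=T$, and $\tilde q$ satisfies \eqref{accretive} on $[\tau_0,T]$.

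\item[Step 2] With this $q$, solve backwards for $h^\sharp=iy^\sharp+w^\sharp$, starting from $h^\sharp(T)=0$:
\[
\omega_k\dot y^\sharp_k=\im(\Pi\cN)_{n_k}(t,q+h^\sharp),\qquad
\Omega_n\dot w^\sharp_n=(\Pi\cN)_n(t,q+h^\sharp)\quad(n\notin\cC).
\]
Let $[\tau_1,T]$ be the largest interval on which $h^\sharp$ satisfies \eqref{hb}. There $q+h^\sharp$ is $M$-decaying, so $\|w^\sharp\|_1\le\frac12\beta^{1/10}$ by Theorem~\ref{dec}(b).

Let $\rho^\sharp$ be the corrector given by Theorem~\ref{dec}(a) for this path, and put $\tilde y=y^\sharp-\im\rho^\sharp$. Then $\tilde y(T)=0$ and, by Taylor's formula,
\begin{equation}\label{yeq}
\omega_k\dot{\tilde y}_k=(J(\tilde q)\tilde y)_k+f_k,\qquad \|f\|_0\le C\tau^{\nu-1}\beta^{1/10}.
\end{equation}
Pair this equation with $\tilde y$, use \eqref{accretive}, and integrate from $\tau$ to $T$. This gives
\[
\tau^\nu\|\tilde y(\tau)\|_{1/2}\le C\int_\tau^T\sigma^{2\nu-1}\beta(\sigma)^{1/10}\,d\sigma\le C\tau^{2\nu}\beta^{1/10}.
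\]
The right-hand side of the equation in \eqref{yeq} is therefore $O(\tau^{2\nu-1}\beta^{1/10})$ in $\ell^2_0$. A second integration yields $\|\tilde y\|_1\le C\tau^{2\nu}\beta^{1/10}$. As $2\nu<\frac1{60}$, it follows that $\|y^\sharp\|_1\le C\varepsilon^{1/60}\beta^{1/12}$. Hence \eqref{hb} is strict, $\tau_1=\tau_0$, and $h^\sharp\in\mathcal K$.

\item[Step 3] The map $h\mapsto h^\sharp$ is continuous, by continuous dependence for ordinary differential equations. Schauder's theorem gives a fixed point $h$, and $c=q+h$ is the required solution. None of the smallness conditions on $\varepsilon$ involved $T$.\qedhere
\end{description}
\end{proof}

\subsection{Main Theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $s\ge2$ is an integer. Choose $p_0\ge\max\{3/\nu,\,48s(s+1)\}$ so large that Proposition~\ref{cascade} applies.
\begin{description}
\item[Step 1] \emph{Existence.} The solutions of Proposition~\ref{bvp} are bounded and uniformly Lipschitz in $\ell^2_1$, which embeds compactly in $\ell^1$. Along a sequence $T\to\infty$ they converge in $\ell^1$, locally uniformly in $\tau$. The limit $c=q+h$ is Lipschitz in $\ell^2_1$, solves \eqref{modal} on $[\tau_0,\infty)$, and satisfies
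\begin{equation}\label{limit}
q(\tau_0)=q^0,\qquad \|c\|_1\le5,\qquad \|c\|_*\le C\tau^{-1/p},\qquad \|h\|_1\le2\beta^{1/12}.
\end{equation}
This proves the decay statement of the theorem. The conserved energy per unit length is $2\eta^2\|c\|_1^2+O(\eta^{p+1})$, and $\|c(\tau_0)\|_1^2\ge\|q^0\|_1^2\ge2$. Thus $\|c(\tau)\|_1\ge1$ for all $\tau$ when $\eta$ is small.

\item[Step 2] \emph{Regularity.} By \eqref{tame} and \eqref{limit}, regularity persists and
\begin{equation}\label{smoothing}
\|\dot c\|_{r+1}\le C\tau^{-1+1/p}\|c\|_r,\qquad r\ge0.
\end{equation}
Suppose that $\|c(\tau_0)\|_r\le C$ for some $r\in[1,s]$, which is true for $r=1$. Iterating \eqref{smoothing} from an exponent in $[0,1]$ gives $\|c(\tau)\|_r\le C\tau^{r/p}$, and then
\[
\|c(\tau)-c(\tau_0)\|_{r+1}\le C\tau^{(r+1)/p}.
\]
For $\Lambda\ge1$, let $P_\Lambda$ be the projection on the modes with $\Omega_n>\Lambda$. Comparing $h(\tau_0)$ with $h(\tau)$ at $\tau=\tau_0\Lambda^{12r}$, we find
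\[
\|P_\Lambda h(\tau_0)\|_1\le C\tau^{-1/12}+C\Lambda^{-r}\tau^{(r+1)/p}\le C\Lambda^{-r+1/4}.
\]
A dyadic summation gives $\|h(\tau_0)\|_{r+1/2}\le C$. Since $q^0$ has finite support, $\|c(\tau_0)\|_{r+1/2}\le C$. After finitely many repetitions, $\|c(\tau_0)\|_s\le C$.

\item[Step 3] \emph{Growth.} Estimate \eqref{smoothing} now gives $\|c\|_r\le C\tau^{(r-1)/p}$ for $r=1,\dots,s$, and hence for all $r\in[1,s]$ by interpolation. Conversely,
\begin{equation}\label{interp}
1\le\|c\|_1\le\|c\|_0^{1-1/r}\|c\|_r^{1/r}
\end{equation}
and $\|c\|_0\le C\tau^{-1/p}$, so $\|c\|_r\ge C^{-1}\tau^{(r-1)/p}$. Finally, $\tau$ is comparable to $1+\eta^{p-1}t$.\qedhere
\end{description}
\end{proof}

\begin{remark}
The almost global stability of \cite{Bam,BDGS} fails for these equations in every $\cH^r$ with $r>1$, so the exclusion of some masses is necessary. Indeed, let $\check c$ solve \eqref{modal} with $\check c(\tau_0)=q^0$, which corresponds to a trigonometric polynomial. By \eqref{limit} and Gronwall's lemma, $\|\check c(\tau)-c(\tau)\|_1\to0$ as $\eta\to0$ for each fixed $\tau$. Interpolating as in \eqref{interp}, we see that its $\cH^r$ norm is multiplied by any prescribed factor within a time $O(\eta^{1-p})$.
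\end{remark}

\section{Conclusions}

Decoupling one $\Q$-resonant class reduces the Klein--Gordon equation, at suitable masses, to a chain along which the energy escapes completely. This gives a positive answer to the problem of unbounded orbits for these equations, with the exact rate of growth of the solutions constructed.

The proof needs a large even power, and the regularity it provides is finite for each $p$. It does not decide the cases of $C^\infty$ data, small or odd $p$, or generic masses. Nor does it apply to the cubic Schr\"odinger equation on $\T^2$.

\appendix
\section*{Appendix: Cascade in the decoupled chain}
\setcounter{section}{1}
\setcounter{equation}{0}

This appendix proves Proposition~\ref{cascade}. The symbols $o(\cdot)$ and $O(\cdot)$ now refer to $a\to\infty$ and are uniform in all other variables. The positive constants $c_a,C_a$ depend only on $a$. The number $\delta$ is chosen last, small in terms of $a$. A prime denotes $\tau\,d/d\tau$.

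By evenness we consider $k\ge0$. We have $\omega_{k+1}+\omega_{k-1}=a\omega_k$, $\omega_1/\omega_0=a/2$, and $a-2/a\le\omega_{k+1}/\omega_k\le a$ for $k\ge1$. Put
\[
X_k=\omega_kq_k,\qquad \Phi_k=q_k^aq_{k+1}q_{k-1},\qquad R_k=a^2\tau\,\frac{q_k^{a-2}q_{k+1}q_{k-1}}{\omega_k}.
\]
Since $q_kF_k(q)=\Phi_{k+1}+\Phi_{k-1}-a\Phi_k$, we have $\sum_{k\in\Z}X_kF_k(q)=0$. Therefore $\|q\|_1$ varies by at most $\int\|e\|_0\,d\tau\le20\delta$.

When $q_k>0$, set
\[
A_k=\frac{a\tau\Phi_{k+1}}{\omega_kq_k^2},\quad B_k=\frac{a\tau\Phi_{k-1}}{\omega_kq_k^2}\quad(k\ge1),\qquad A_0=\frac{2a\tau\Phi_1}{q_0^2},\quad B_0=0,
\]
and
\[
V_k=1+A_k+B_k-R_k,\qquad W_k=W_{-k}=a\,q_k'/q_k.
\]
The equation for $q_k$ and the definitions give
\begin{equation}\label{basic}
W_k=V_k-1+\frac{a\tau e_k}{X_k},\qquad A_k=\big(1+O(a^{-2})\big)R_{k+1}\frac{q_{k+1}^2}{q_k^2}.
\end{equation}
Wherever the amplitudes involved are positive,
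\begin{equation}\label{logder}
\begin{aligned}
R_k'&=R_k\big(1+W_k+(W_{k+1}+W_{k-1}-2W_k)/a\big),\\
A_k'&=A_k\big(1+W_{k+1}+(W_{k+2}-W_k)/a\big),\\
B_k'&=B_k\big(1+W_{k-1}+(W_{k-2}-W_k)/a\big).
\end{aligned}
\end{equation}

We divide time into stages $K=2,3,\dots$, where $K$ is the position of the front. Let
\[
\lambda=1+100/a,\qquad \Theta_j=0.95+4(\lambda^j-1),\qquad N=\sqrt a\,\tau\,q_K^aq_{K-1}.
\]
The conditions of stage $K$ are the following.
\begin{itemize}
\item[(S1)] $q_0,\dots,q_K>0$, and $a^{3/4}\le\Phi_{k+1}/\Phi_k\le a^{5/4}$ for $0\le k\le K-2$.
\item[(S2)] $-4\lambda^j\le V_k\le\Theta_j$ for $0\le k\le K-1$, where $j=K-1-k$.
\item[(S3)] $X_K\ge\frac12a^{-1/4}$, $\frac12\le R_{K-1}\le3$, $|R_K|\le3$ and $N\le3$.
\item[(S4)] $-a^{-1}\le X_{K+1}\le a^{-1/4}$ and $\sum_{k\ge K+2}X_k^2\le a^{-4}$.
\end{itemize}
Stage $K$ starts at a time $\sigma_K$ at which these conditions are strict and
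\begin{equation}\label{start}
\tfrac34\le a^{1/4}X_K\le2,\qquad |X_{K+1}|\le a^{-2}.
\end{equation}
It ends when an inequality first ceases to be strict, or at time $T$. We show that before $T$ this can happen only through $X_{K+1}=a^{-1/4}$, and that stage $K+1$ starts at that moment.

\medskip\noindent\textbf{Step 1.} \emph{Initial data.}
Define $q^0$ by $X_1=1$, $X_2=a^{-1/4}$, $X_k=0$ for $k\ge3$, and by choosing $q_0>0$ with $\Phi_1=\frac a4\Phi_0$. The last condition reads $(q_1/q_0)^{a-1}=aq_1/(4q_2)$. Hence $q_1/q_0=1+o(1)$ and $2\le\|q^0\|_1^2=2+o(1)$.

Choose $\tau_0$ so that $R_1=1$. Then $\tau_0=(a/2)^aa^{O(1)}\ge1$. For $K=2$ we find
\[
R_0=2A_0=2+o(1),\qquad V_0,\,V_1,\,N=o(1),\qquad R_2=0.
\]
So stage $2$ starts at $\sigma_2=\tau_0$, also after a $\delta$-perturbation of the data. Moreover, $\|q\|_1^2=2+o(1)$ at all times.

\medskip\noindent\textbf{Step 2.} \emph{Sizes during a stage.}
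Let $d_k=\log(q_{k+1}/q_k)$, so that $d_{-1}=-d_0$. For $0\le k\le K-2$,
\begin{equation}\label{deq}
ad_k+d_{k+1}+d_{k-1}=\log(\Phi_{k+1}/\Phi_k).
\end{equation}
Taking the largest $|d_k|$ in this range and using (S1), we get
\[
(a-2)\max_{0\le k\le K-2}|d_k|\le\tfrac54\log a+|d_{K-1}|.
\]
We also have the identity
\[
\frac N{R_{K-1}}=a^{-3/2}X_K\frac{\omega_{K-1}}{\omega_K}\,e^{(a-2)d_{K-1}+d_{K-2}}.
\]
Together with (S3), these give
\begin{equation}\label{logN}
\log N=(a-2+o(1))\,d_{K-1}+O(\log a).
\end{equation}
Hence $d_{K-1}\le o(1)$. In the other direction, $X_{K-1}\le2$ and (S3) give $e^{-d_{K-1}}\le4a^{5/4}$. Thus $d_k=O(a^{-1}\log a)$ for $k\le K-2$. Returning to \eqref{deq}, we obtain $d_k\ge0.7\,a^{-1}\log a$ for $0\le k\le K-3$. By \eqref{basic},
\begin{equation}\label{Agrow}
A_{K-2}=(1+o(1))R_{K-1},\qquad A_k\ge\Big(1+\frac{\log a}a\Big)R_{k+1}\quad(k\le K-3).
\end{equation}
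The definitions and (S1) also give
\begin{equation}\label{Bsize}
0\le B_k\le a^{-7/4}R_k\quad(k\le K-1),\qquad B_K=R_{K-1}\frac{\omega_{K-1}}{a\omega_K}e^{-2d_{K-1}}=O(\sqrt a).
\end{equation}

Next, (S3) implies
\begin{equation}\label{time}
c_a\,\omega_K^p\le\tau\le a^{a/3}\omega_K^p.
\end{equation}
The lower bound follows from $R_{K-1}\ge\frac12$ and $|q_k|\le2/\omega_k$. For the upper bound, $N\le3$ and $q_{K-1}\ge q_K/2$ give $\tau\le6q_K^{-p}\le6(2a^{1/4}\omega_K)^p$.

The amplitudes $q_0,\dots,q_{K-2}$ increase geometrically. Applying the Cauchy--Schwarz inequality to the remaining ones, we get
\[
\|q\|_*\le C_a/\omega_K\le C_*\tau^{-1/p}.
\]
So \eqref{decay} holds during every stage.

The upper bounds on $d_k$ give $X_k\ge q_k\ge c_a\omega_K^{-2}$ for $k\le K$. In particular, the positivity in (S1) cannot be lost. Moreover, $a\tau|e_k|/X_k\le C_a\delta\,\tau^{2/p-1/20}$ by \eqref{time}. For small $\delta$, therefore,
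\begin{equation}\label{W}
|W_k-(V_k-1)|\le a^{-3},\qquad 0\le k\le K.
\end{equation}
By (S2), $W_{K-1}\le-0.04$, while $a^{-2}\le X_{K-1}\le2$. This bounds the duration of the stage:
\begin{equation}\label{length}
\log(\tau/\sigma_K)=O(a\log a).
\end{equation}

\medskip\noindent\textbf{Step 3.} \emph{Ahead of the front.}
For $k\ge K+1$ we have $|q_k|,|q_{k+1}|\le1/\omega_k$ and $|q_{k-1}|\le2a/\omega_k$. By \eqref{time}, $\tau\omega_k^{-p}\le a^{-(k-K)a/2}$. Hence, for $k\ge K+1$, each of
\begin{equation}\label{tail}
\tau|q_k^aq_{k\pm1}|,\qquad a\tau|q_k^{a-1}q_{k+1}q_{k-1}|,\qquad |R_k|,\qquad \tau|q_k|^a/\omega_k
\end{equation}
is at most $2a^3a^{-(k-K)a/2}$. In particular, $A_K=O(a^{-a/3})$.

It follows that during stage $K$ the term $F_k$ changes $X_k$, for $k\ge K+2$, by at most $a^{-(k-K-1)a/3}$. Summing over $k$ and over this and all earlier stages, we find
\[
\Big(\sum_{k\ge K+2}X_k^2\Big)^{1/2}\le O(a^{-a/3})+21\delta<a^{-2}.
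\]
The last inequality in (S4) therefore stays strict.

\medskip\noindent\textbf{Step 4.} \emph{The front.}
Put $Y=\sqrt a\,X_{K+1}$ and $Z=\int_{\sigma_K}^\tau N\,d\sigma/\sigma$. The equation for $q_{K+1}$, with \eqref{start} and \eqref{tail}, gives $Y=Z+O(a^{-3/2})$. Since $Z\ge0$, we have $X_{K+1}>-a^{-1}$. Also
\begin{equation}\label{RK}
R_K=\frac{a\omega_K}{\omega_{K+1}}\,\frac{NY}{X_K^2}.
\end{equation}
By (S2), \eqref{Bsize} and \eqref{W}, we have $W_K=O(\sqrt a)$ and $W_{K-1},W_{K-2}=O(1)$. Consequently,
\begin{equation}\label{front}
\begin{gathered}
N'=N\big(V_K+o(1)\big),\qquad R_{K-1}'=R_{K-1}\big(V_{K-1}+o(1)\big),\\
V_{K-1}=1+A_{K-1}-R_{K-1}+o(1).
\end{gathered}
\end{equation}

Whenever $N\ge a^{-10}$, formula \eqref{logN} gives $d_{K-1}=o(1)$. Then $B_K=o(1)$, and $X_k=O(X_{k+1}/a)$ for all $k<K$. Since $\|q\|_1^2=2+o(1)$, this forces $X_K=1+o(1)$. By \eqref{start}, the stage therefore begins with $N<a^{-10}$.

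\smallskip
\emph{Before $N$ reaches $a^{-10}$.} By \eqref{length}, \eqref{RK} and \eqref{basic}, the quantities $Z$, $R_K$ and $A_{K-1}$ are $O(a^{-8})$. As $B_K>0$, we have $W_K\ge-2a^{-3}$. By \eqref{length}, $\log X_K$ decreases by at most $o(1)$. Moreover, $V_{K-1}=1-R_{K-1}+o(1)$, so $R_{K-1}'$ is positive at $R_{K-1}=\frac12$ and negative at $R_{K-1}=3$. Thus (S3) and the case $j=0$ of (S2) stay strict.

\smallskip
\emph{After $N$ reaches $a^{-10}$.} While $N\ge a^{-10}$, formulas \eqref{RK} and \eqref{basic} show that $R_K$ and $A_{K-1}$ both equal $NZ+o(1)$. So \eqref{front} becomes
\begin{equation}\label{front2}
N'=N\big(1-NZ+o(1)\big),\qquad R_{K-1}'=R_{K-1}\big(1+NZ-R_{K-1}+o(1)\big).
\end{equation}
Since $Z\le2a^{1/4}$, we have $N'>0$ when $N=a^{-10}$. Hence $N$ stays above this value for the rest of the stage.

Put $D=N/R_{K-1}$ and use $Z$ as the independent variable. Then
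\[
\frac{dN}{dZ}=1-ZN+o(1),\qquad \frac{dD}{dZ}=1-2ZD+o(1),
\]
and $Z,N,D$ are initially $o(1)$. Solving these linear equations gives
\[
ZN=2\Gamma(Z/\sqrt2)+o(1),\qquad ZD=\Gamma(Z)+o(1),\qquad \Gamma(Z):=Z\int_0^Ze^{z^2-Z^2}dz.
\]
The function $\Gamma$ tends to $\frac12$ at infinity, and $0\le\Gamma\le0.8$. Indeed, for $Z^2\le\frac32$ the inequality $z^2\le zZ$ gives $\Gamma\le1-e^{-Z^2}<0.8$. For $Z^2\ge\frac32$, the derivative $\Gamma/Z+Z(1-2\Gamma)$ is negative wherever $\Gamma=0.8$.

It follows that $-o(1)\le R_K\le1.6+o(1)$. Since also $N\le(1+o(1))Z+o(1)$, we get $N<2$. By \eqref{front2}, $R_{K-1}$ can reach neither $\frac12$ nor $3$. Finally,
\[
V_{K-1}=1-R_{K-1}(1-ZD)+o(1)\in[-2-o(1),\,0.9+o(1)].
\]
Again (S3) and the case $j=0$ of (S2) stay strict.

\medskip\noindent\textbf{Step 5.} \emph{Behind the front.}
Let $0\le k\le K-2$, so that $j=K-1-k\ge1$. Fix $\gamma>0$ with $4(e^{100\gamma}-1)\le0.01$ and put $j_*=\lfloor\gamma a\rfloor$. Then $\Theta_j\le0.96$ for $j\le j_*$. By (S2),
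\begin{equation}\label{rec}
R_k\ge A_k+1-\Theta_j.
\end{equation}
For $j\le j_*$, induction with \eqref{Agrow} and \eqref{rec} gives
\[
0.4\le A_k\le R_k,\qquad R_k\ge0.04\sum_{i=0}^{j-1}\Big(1+\frac{\log a}a\Big)^i.
\]
We claim that
\begin{equation}\label{Rbig}
R_k\ge a^{1+\gamma/2}\lambda^j\qquad\text{for }j\ge j_*.
\end{equation}
For $j=j_*$ this follows from the sum above. For larger $j$ it follows inductively from \eqref{Agrow} and \eqref{rec}, because $\Theta_j\le4\lambda^j$ and $(\log a-100)\,a^{\gamma/2}\ge4\lambda$.

Now use $R_k=A_k+B_k+1-V_k$ with (S2) and \eqref{Bsize}. For $j\le j_*$ it gives $(1-a^{-7/4})R_k\le A_k+6$. For $j>j_*$ it gives $A_k/R_k=1+o(1)$, by \eqref{Rbig}. In both cases
\begin{equation}\label{ratio}
\tfrac1{20}\le A_k/R_k\le2.
\end{equation}
The ratio $\Phi_{k+1}/\Phi_k$ equals $aA_k/R_k$, or half of this when $k=0$. Hence (S1) stays strict.

It remains to treat (S2). We have $|W_i|\le6\lambda^j$ whenever $|i-k|\le2$ and $|i|\le K-1$. Insert this in \eqref{logder}, and use \eqref{Bsize}, \eqref{W} and \eqref{ratio}. The result is
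\begin{equation}\label{Veq}
V_k'=A_kV_{k+1}-R_kV_k+\mathcal E_k,\qquad |\mathcal E_k|\le\frac{60R_k\lambda^j}a+O(a^{-1/2}).
\end{equation}
The last term is needed only for $j=1$, where $A_kW_K/a=O(a^{-1/2})$. Note that
\[
\Theta_j-\Theta_{j-1}=4(\lambda^j-\lambda^{j-1})\ge200\lambda^j/a.
\]

If $V_k=\Theta_j$, then $A_k\le R_k+\Theta_j-1$ and $V_{k+1}\le\Theta_{j-1}$. So \eqref{Veq} gives
\[
V_k'\le-\frac{140R_k\lambda^j}a+(\Theta_j-1)\Theta_{j-1}+o(1).
\]
This is negative. For $j\le j_*$ the middle term is at most $-0.038$. For $j>j_*$ it is at most $16\lambda^{2j}$, while the first term is at most $-140a^{\gamma/2}\lambda^{2j}$ by \eqref{Rbig}.

If $V_k=-4\lambda^j$, then $A_k\le R_k-1$ and $V_{k+1}\ge-4\lambda^{j-1}$. So \eqref{Veq} gives
\[
V_k'\ge4+\frac{140R_k\lambda^j}a-o(1)>0.
\]
Neither bound in (S2) can thus be reached from inside.

\medskip\noindent\textbf{Step 6.} \emph{The next stage.}
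A stage that ends before $T$ must end with $Y=a^{1/4}$. At that time $N\ge a^{-10}$, because $Z=O(a^{-8})$ until $N$ reaches this value. Since $\Gamma\to\frac12$, Step 4 gives
\[
R_K=1+o(1),\qquad V_K=o(1),\qquad \frac{\Phi_K}{\Phi_{K-1}}=\frac{aA_{K-1}}{R_{K-1}}=a\big(\tfrac12+o(1)\big).
\]
By Step 3, $|X_{K+2}|<a^{-2}$, and both $R_{K+1}$ and $\sqrt a\,\tau q_{K+1}^aq_K$ are $o(1)$. The bounds (S2) for $k\le K-1$ become weaker when $K$ increases. So the conditions of stage $K+1$ hold strictly, together with \eqref{start}.

By \eqref{time}, finitely many stages cover $[\tau_0,T]$. This proves \eqref{decay}.

\medskip\noindent\textbf{Step 7.} \emph{The quadratic form.}
By \eqref{form},
\[
\tau\sum_ky_k(J(q)y)_k=\sum_{k\in\Z}\Big(\frac{a-1}aR_{|k|}\,\omega_ky_k^2-2\tau q_k^a\,y_{k-1}y_{k+1}\Big).
\]
For $|k|\le K-2$ we use
\[
2q_k^a|y_{k-1}y_{k+1}|\le\Phi_k\Big(\frac{y_{k-1}^2}{q_{k-1}^2}+\frac{y_{k+1}^2}{q_{k+1}^2}\Big).
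\]
After multiplication by $\tau$ and summation, the coefficient of $\omega_ky_k^2$ is at most $(A_{|k|}+B_{|k|})/a$ for $|k|\le K-2$, and at most $B_{K-1}/a$ for $|k|=K-1$. By \eqref{Bsize} and \eqref{ratio} it is at most $3R_{|k|}/a$, so the diagonal terms absorb it.

For $|k|\ge K-1$ we use $\omega_k^2\le\omega_{k-1}\omega_{k+1}$, which gives
\[
2\tau|q_k^ay_{k-1}y_{k+1}|\le\frac{\tau|q_k|^a}{\omega_k}\big(\omega_{k-1}y_{k-1}^2+\omega_{k+1}y_{k+1}^2\big).
\]
The factor $\tau|q_k|^a/\omega_k$ is $o(1)$. For $|k|>K$ this is \eqref{tail}, and the two remaining values are
\[
\frac{\tau q_{K-1}^a}{\omega_{K-1}}=\frac{R_{K-1}}{a^2}\,e^{d_{K-2}-d_{K-1}}=O(a^{-3/4}),\qquad
\frac{\tau q_K^a}{\omega_K}=\frac{Ne^{d_{K-1}}}{\sqrt a\,X_K}=O(a^{-1/4}).
\]
Finally, $R_k\ge-o(1)$ for $k\ge K$, by Steps 3 and 4. Altogether
\[
\tau\sum_ky_k(J(q)y)_k\ge-o(1)\,\|y\|_{1/2}^2.
\]
For large $a$ this is \eqref{accretive}, and Proposition~\ref{cascade} is proved.\hfill$\Box$

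\end{document}
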